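\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rank}{rank}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Cohen--Lenstra universality at all primes]{Cohen--Lenstra universality at all primes,\\ down to the sharp sparsity threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an $n\times(n+u)$ integer matrix with independent entries, each lying in any residue class modulo any prime with probability at most $1-\alpha$. For bounded entries and $u\ge1$, we prove that the whole cokernel of $M$ converges to the Cohen--Lenstra distribution as soon as $\alpha n-\log n\to\infty$. For polynomially bounded entries the threshold is $\alpha n=\log n+2\log\log n-\log\log\log n$. Both thresholds are sharp. For constant $\alpha$, the entries may be doubly exponential in $n$. For $u=0$ we obtain the probability that the cokernel is cyclic. The previous result for the whole cokernel, due to Nguyen and Wood, required identically distributed, polynomially bounded entries and $\alpha n\ge n^{\eps}$.
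\end{abstract}

\maketitle

\section{Introduction}

A random integer $\xi$ is \emph{$\alpha$-balanced at} a prime $p$ if $\P(\xi\equiv r \bmod p)\le1-\alpha$ for every $r$. It is \emph{$\alpha$-balanced} if this holds at every prime. Fix $u\ge0$, let $M$ be an $n\times(n+u)$ matrix with independent entries, and put $\cok M=\Z^n/M\Z^{n+u}$. The laws of the entries and the parameter $\alpha$ may depend on $n$.

\subsection{Previous results}
Let $S$ be a finite set of primes and $\Z_S=\prod_{p\in S}\Z_p$. Wood \cite[Corollary 3.4]{W} proved that if the entries are $\alpha$-balanced for a fixed $\alpha>0$, then
\begin{equation}\label{eq:local}
\lim_{n\to\infty}\P(\cok M\otimes\Z_S\simeq G)=\frac1{|G|^u|\Aut G|}\prod_{p\in S}\prod_{k\ge u+1}(1-p^{-k})
\end{equation}
for every finite abelian group $G$ whose order has all its prime factors in $S$. This has since been improved in two directions.

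\emph{Fixed primes.} Nguyen and Wood \cite[Theorem 4.1]{NW} allowed $\alpha n/\log n\to\infty$. The range $\alpha n\ge(1+\delta)\log n$ was reached by Lee \cite{L} over $\F_p$ and by Jung, Lee and Yu \cite{JLY} over $\Z_p$. Over $\F_p$, Shen \cite{S} reached $\alpha n-\log n\to\infty$, even for rational canonical forms. Related work at a fixed prime includes \cite{Inh,Par,Roots}.

\emph{All primes at once.} Results at fixed primes do not determine the law of $\cok M$, or even the probability that $M$ is surjective. Nguyen and Wood \cite[Theorems 1.1 and 1.2]{NW} proved that
\begin{align}
\lim_{n\to\infty}\P(\cok M\simeq G)&=\frac1{|G|^u|\Aut G|}\prod_{k\ge u+1}\zeta(k)^{-1}
&&(u\ge1,\ G\text{ finite abelian}),\label{eq:global}\\
\lim_{n\to\infty}\P(\cok M\text{ is cyclic})&=\prod_p\Big(1+\frac1{p^{u+1}(p-1)}\Big)\prod_{k\ge u+2}\zeta(k)^{-1}
&&(u\ge0).\label{eq:cyclic}
\end{align}
They assume that the entries are identically distributed, bounded by $n^T$, and $\alpha$-balanced with $\alpha\ge n^{-1+\eps}$, for fixed $T,\eps>0$. A version of their surjectivity theorem for affine Bernoulli matrices appears in \cite[Appendix A]{Dav}. For $\alpha$ of order $\log n/n$, Nguyen and Paquette \cite{NP} proved surjectivity results in which $u$ is comparable to $n$. To our knowledge these are the best previous results covering all primes for matrices with independent entries.

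\subsection{New results}
We remove the assumption of identical distribution, lower $\alpha$ to its sharp threshold, and allow doubly exponential entries.

\begin{theorem}\label{thm:main}
Fix $u\ge0$. Let $M$ be an $n\times(n+u)$ matrix with independent $\alpha$-balanced integer entries, not necessarily identically distributed, of absolute value at most $B=B_n\ge16$. Then \eqref{eq:global} and \eqref{eq:cyclic} hold in each of the following cases.
\begin{enumerate}
\item[(a)] $B$ is bounded and $\alpha n-\log n\to\infty$.
\item[(b)] $B=n^T$ with $T>0$ fixed, and $\alpha n-(\log n+2\log\log n-\log\log\log n)\to\infty$.
\item[(c)] $\log\log B=o(n)$ and $\alpha n\ge(1+\delta)(\log n+\log\log B)$ with $\delta>0$ fixed.
\item[(d)] $\alpha n\ge C_0(\log n+\log\log B)$, where $C_0$ is an absolute constant.
\end{enumerate}
\end{theorem}

For example, take an $n\times(n+1)$ matrix of independent Bernoulli variables of mean $\alpha\le1/2$, with $\alpha n-\log n\to\infty$. It maps onto $\Z^n$ with probability tending to $\prod_{k\ge2}\zeta(k)^{-1}\approx0.4358$. In Wood's setting of fixed $\alpha$, case (d) allows $B=\exp(\exp(\alpha n/2C_0))$.

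The thresholds in (a) and (b) are exact. The leading constant in (c) and the double exponential in (d) are also optimal.

\begin{proposition}\label{prop:sharp}
Fix $u\ge1$. In each case below there are i.i.d.\ $\alpha$-balanced entries, bounded by $B$, for which \eqref{eq:global} fails for some $G$.
\begin{enumerate}
\item[(a)] $B=1$ and $\alpha n\le\log n+O(1)$.
\item[(b)] $B=n^T$ with $T>0$ fixed, and $\alpha n\le\log n+2\log\log n-\log\log\log n+O(1)$.
\item[(c)] $B\to\infty$, $\log\log B=o(n)$ and $\alpha n\le(1-\delta)(\log n+\log\log B)$ with $\delta>0$ fixed.
\item[(d)] $B=\exp(\exp n)$ and $\alpha=1/2$.
\end{enumerate}
\end{proposition}

Theorem \ref{thm:main} follows from a single criterion. Throughout the paper we write
\[
d=\alpha n,\qquad L=\frac{\log B}{\log\log B},\qquad \tau=e^{-(1-5\sqrt\alpha)d},\qquad \eta=n\tau\min(B,dL).
\]
With $\alpha_0>0$ a small absolute constant, the criterion is
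\begin{equation}\label{H}
\log n\le d\le\alpha_0n\qquad\text{and}\qquad\eta\to0.\tag{H}
\end{equation}
The main estimate is the following.

\begin{theorem}\label{thm:large}
Let $m\in\{n,n+1\}$, and let $M$ be an $n\times m$ matrix with independent $\alpha$-balanced integer entries bounded by $B\ge16$. Assume \eqref{H}. Then, uniformly in $z\ge2$,
\[
\P\big(\rank_{\F_p}M\le m-2\text{ for some prime }p>z\big)=O(1/z+\eta).
\]
\end{theorem}

For the primes $p\le z$ we need the next statement. We do not claim the fixed-prime threshold as new (compare \cite{S}). We include a short proof, which uses no moments, because we need prime powers, several primes and all $u$.

\begin{theorem}\label{thm:local}
Let $M$ be an $n\times(n+u)$ matrix with independent entries in $\Z$ or $\Z_S$ that are $\alpha$-balanced at each $p\in S$. If $\alpha n-\log n\to\infty$, then \eqref{eq:local} holds.
\end{theorem}

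\subsection{Method and credit}
We use the swapping method of Kahn, Koml\'os and Szemer\'edi \cite{KKS} and a sumset argument going back to Hal\'asz \cite{Ha}. These were adapted to $\F_p$ by Maples \cite{Ma}; see also \cite{NP}. As in \cite{NP,NW}, we use the fact that a nonzero minor has few prime factors. We average over columns as in \cite{RV}, and reduce to two-point laws as in \cite{L}. There are three new ingredients.
\begin{itemize}
\item A supermartingale excludes sparse kernel vectors modulo all primes at once, with a sharp bound (Section \ref{sec:sparse}).
\item The swap is performed over $\Z$, and the primes are counted \emph{after} swapping (Section \ref{sec:swap}). This replaces the inverse Littlewood--Offord and lifting arguments for large primes in \cite{NW}, which are the source of the restriction $\alpha\ge n^{-1+\eps}$ there.
\item We swap in random walks with a prescribed number of steps, at several scales, and use a relative form of Odlyzko's lemma \cite{O} (Section \ref{sec:fourier}). This gives the error $\tau$, whose exponent is sharp as $\alpha\to0$.
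\end{itemize}

\section{Preliminaries}

We always take $n$ large, and $\alpha_0$ small enough for the finitely many requirements below. Implied constants are absolute unless indicated. An $\alpha$-balanced variable is $\alpha'$-balanced for $\alpha'\le\alpha$, so we may decrease $\alpha$ when convenient.

For $B\ge16$ we have $\sqrt{\log B}\le L\le\log B\le\sqrt B$. Hence \eqref{H} implies
\begin{equation}\label{eq:sizes}
e^{-d}\le\tau\le nL\tau\le\eta\le1,\qquad n\le e^d,\qquad L\le e^d,\qquad\log B\le e^{2d}.
\end{equation}

For an integer matrix $A$, let $V_p(A)$ and $V_\Q(A)$ be its column spans over $\F_p$ and $\Q$. Call $p$ a \emph{torsion prime} of $A$ if $\dim V_p(A)<\dim V_\Q(A)$. By the Smith normal form, this means that $\cok A$ has an element of order $p$. We write $A_{-R}$ for $A$ with the columns indexed by $R$ deleted, and $e_i$ for the standard basis vectors.

\begin{lemma}\label{lem:primes}
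Let $A$ be an integer matrix with $s$ rows and entries bounded by $B\ge16$, and put $D=(B\sqrt s)^s$. Every torsion prime of $A$ is at most $D$. The number of torsion primes is at most $\log_2D$, and is $O(sL)$.
\end{lemma}

\begin{proof}
All torsion primes divide a fixed nonzero minor of maximal size. By Hadamard's inequality, this minor has absolute value at most $D$. An integer in $[1,D]$ has $O(\log D/\log\log D)$ distinct prime factors. Finally, $\log D=s\log B+\frac s2\log s$ and $\log\log D\ge\log s+\log\log B$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $\alpha<1/2$. A finitely supported law with all atoms at most $1-\alpha$ is a mixture of laws with exactly two atoms, of masses $1-\alpha$ and $\alpha$. Two independent samples from it differ with probability at least $2\alpha(1-\alpha)$.
\end{lemma}

\begin{proof}
At a vertex of the polytope $\{0\le x_i\le1-\alpha,\ \sum x_i=1\}$, at most one coordinate lies strictly between $0$ and $1-\alpha$. So the nonzero coordinates of a vertex are $1-\alpha$ and $\alpha$. The second claim follows from the convexity of $\sum x_i^2$.
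\end{proof}

We use three standard facts. The right side of \eqref{eq:local} sums to $1$ over $G$, and so does that of \eqref{eq:global} \cite[Corollary 3.7]{CL}. Hoeffding's inequality says that a sum of at most $n$ independent mean-zero variables in $[-1,1]$ has absolute value at least $\eps n$ with probability at most $2e^{-\eps^2n/2}$. Kneser's theorem \cite[Theorem 5.5]{TV} implies that finite nonempty subsets $T,T'$ of an abelian group satisfy $|T+T'|\ge|T|+|T'|-1$ whenever $T+T'$ has trivial stabilizer.

\section{Sparse kernel vectors}\label{sec:sparse}

In this section $\log n\le d\le\alpha_0n$. Let $F$ be $\F_p$ or $\Q$. Call a subspace of $F^s$ \emph{admissible} if it contains none of $e_1,\dots,e_s$. If $w^{\mathsf T}A=0$ and $w$ has support $I\neq\emptyset$, then the submatrix formed by the rows in $I$ has admissible column span. Put
\[
t=\min\big(s,\lfloor1/(4\alpha)\rfloor\big),\qquad\theta_s=1-t\alpha(1-t\alpha).
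\]

\begin{lemma}\label{lem:mart}
Let $A$ be an $s\times m$ matrix over $F$ with independent, finitely supported entries whose atoms are at most $1-\alpha$. Let $V_j$ be the span of its first $j$ columns. For $0\le j\le k\le m$,
\[
\P(V_k\text{ is admissible}\mid\text{the first $j$ columns})\le2^s\theta_s^{\,k-j}.
\]
\end{lemma}

\begin{proof}
Let $\Phi(V)=2^{-\dim V}$ if $V$ is admissible, and $\Phi(V)=0$ otherwise. Enlarging $V$ cannot increase $\Phi$. Since $2^{-s}\le\Phi\le1$ on admissible spaces, it suffices to prove
\[
\E\,\Phi(V+FX)\le\theta_s\Phi(V)
\]
for a fixed $V$ and a column $X$.

Apply Lemma \ref{lem:two} to each coordinate and condition on the last $s-t$ coordinates. We may then assume that $X=x+\sum_{i\le t}\beta_ic_ie_i$, where $x$ and the $c_i\ne0$ are fixed and the $\beta_i$ are independent Bernoulli variables of mean $\alpha$.

Suppose $x\in V$. With probability $t\alpha(1-\alpha)^{t-1}$, exactly one $\beta_i$ equals $1$. In that case $e_i\in V+FX$, so $\Phi$ drops to $0$.

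Suppose $x\notin V$. With probability $(1-\alpha)^t$ we have $X=x$, and $\Phi$ drops by at least half.

Since $t\alpha\le1/4$ and $(1-\alpha)^t\ge1-t\alpha$, the expected drop is at least $t\alpha(1-t\alpha)\Phi(V)$ in both cases.
\end{proof}

\begin{lemma}\label{lem:allp}
Let $A$ be an $s\times m$ matrix, $m\le2n$, with independent $\alpha$-balanced integer entries bounded by $B$. Let $P_s$ be the probability that $V_p(A)$ is admissible for some prime $p$. Then
\[
P_s\le(2B\sqrt s)^s\theta_s^m\qquad\text{and}\qquad P_s=O(dL\,16^s\theta_s^m).
\]
\end{lemma}

\begin{proof}
We first note that for any integer matrix $A'$:
\begin{quote}
$(*)$ if $V_p(A')$ is admissible and $p$ is not a torsion prime of $A'$, then $V_\Q(A')$ is admissible.
\end{quote}
Indeed, if $e_i\in V_\Q(A')$, then $e_i$ has finite order in $\cok A'$. This order is prime to $p$, so $e_i\in V_p(A')$.

By $(*)$ and Lemma \ref{lem:primes}, it is enough to consider $\Q$ and the primes up to $(B\sqrt s)^s$. Lemma \ref{lem:mart} and a union bound give the first estimate.

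For the second, write $\theta=\theta_s$ and let $A_j$ consist of the first $j$ columns. Let $I_j$ be the indicator of the event that $V_\Q(A_{j-1})$ is admissible and $V_\Q(A_j)\ne V_\Q(A_{j-1})$.

Suppose $V_p(A)$ is admissible but $V_\Q(A)$ is not. By $(*)$, there is a first $j\ge1$ such that $p$ is a torsion prime of $A_j$. Then $V_\Q(A_{j-1})$ is admissible, again by $(*)$, and
\[
\dim V_\Q(A_j)>\dim V_p(A_j)\ge\dim V_p(A_{j-1})=\dim V_\Q(A_{j-1}).
\]
So $I_j=1$. Condition on $A_j$ and apply Lemma \ref{lem:mart} to each of its $O(sL)$ torsion primes. This gives
\[
P_s\le2^s\theta^m+O(sL)\,2^s\theta^m\,\E\sum_{j=1}^m\theta^{-j}I_j.
\]
Let $\sigma$ be the first $j$ for which $V_\Q(A_j)$ is not admissible, or $m$ if there is none. At most $s$ of the $I_j$ are nonzero, and they all have $j\le\sigma$. So the sum is at most $s\theta^{-\sigma}$. Since $\theta^{-1}-1\le2s\alpha$, Lemma \ref{lem:mart} gives
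\[
\E\,\theta^{-\sigma}=1+(\theta^{-1}-1)\sum_{j=0}^{m-1}\theta^{-j}\P(\sigma>j)\le1+2s\alpha m2^s=O(ds2^s).
\]
Thus $P_s=O(dLs^34^s\theta^m)$, and $s^3\le4^s$.
\end{proof}

Fix a small absolute constant $c\in(0,1/2)$, specified in the next proof. Call a vector \emph{sparse} if it is nonzero and has at most $cn$ nonzero coordinates.

\begin{proposition}\label{prop:sparse}
Fix $h\ge0$. Let $A$ be an $n'\times m$ matrix with independent entries, where $|n'-n|\le h$ and $|m-n|\le h$.
\begin{enumerate}
\item[(a)] Suppose the entries are $\alpha$-balanced at a prime $p$, and $n\tau\to0$. The probability that $w^{\mathsf T}A=0$ for some sparse $w\in\F_p^{n'}$ is $O_h(n\tau)$.
\item[(b)] Suppose the entries are $\alpha$-balanced integers bounded by $B$, and \eqref{H} holds. The probability that $w^{\mathsf T}A=0$ for some prime $p$ and some sparse $w\in\F_p^{n'}$ is $O_h(\eta)$.
\end{enumerate}
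\end{proposition}

\begin{proof}
We take a union bound over the support of $w$. Let $s$ be its size.

If $s>1/(4\alpha)$, then $1/8\le t\alpha\le1/4$, so $\theta_s\le0.9<e^{-1/10}$. We can therefore choose $c$, independently of $h$, so that for large $n$
\begin{equation}\label{eq:bigs}
\sum_{1/(4\alpha)<s\le cn}\binom{n'}s16^s\theta_s^m\le e^{-n/20}.
\end{equation}

If $s\le1/(4\alpha)$, then $\theta_s\le e^{-s\alpha(1-s\alpha)}$. Using $\binom{n'}s\le(en'/s)^s$, we get
\[
\binom{n'}ss^{s/2}\theta_s^m\le(C_hb_s)^s,\qquad\text{where } b_s=ns^{-1/2}e^{-d+d\alpha s}.
\]
For $s\le4$ we have $b_s\le n\tau$. The function $\log b_s$ is convex in the real variable $s$, and
\[
b_{1/(4\alpha)}=2\sqrt{nd}\,e^{-3d/4}\le2\sqrt d\,e^{-d/4}.
\]
Hence $b_s\le\max(n\tau,2\sqrt d\,e^{-d/4})$ throughout this range. Suppose $1\le x\le2d^2$ and $xn\tau\to0$. Summing separately over $s\le4$ and $s\ge5$ gives
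\begin{equation}\label{eq:smalls}
\sum_{1\le s\le1/(4\alpha)}\binom{n'}s(x\sqrt s)^s\theta_s^m=O_h\big(xn\tau+(x\sqrt d\,e^{-d/4})^5\big)=O_h(xn\tau).
\end{equation}

Part (a) follows from Lemma \ref{lem:mart}, \eqref{eq:bigs}, and \eqref{eq:smalls} with $x=2$.

For (b), first use the second bound of Lemma \ref{lem:allp}. By \eqref{eq:sizes}, the range \eqref{eq:bigs} contributes $O(dLe^{-n/20})=O(e^{-d})$, provided $\alpha_0\le1/60$. The range \eqref{eq:smalls}, with $x=16$, contributes $O_h(dLn\tau)$. This proves (b) if $dL\le B$. If $B<dL$, then $B\le d^2$ because $L\le\sqrt B$. In the range \eqref{eq:smalls} we then use the first bound of Lemma \ref{lem:allp}, with $x=2B$, and obtain $O_h(Bn\tau)$.
\end{proof}

\section{Finitely many primes}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Decrease $\alpha$ so that $d\le2\log n$ and still $d-\log n\to\infty$. Then $n\tau\to0$. Let $a$ be the exponent of $G$ multiplied by $\prod_{p\in S}p$. The event in \eqref{eq:local} says that $M\bmod a$ has cokernel isomorphic to $G$, so we work over $\Z/a\Z$. Let $X_j$ denote the columns of $M$.

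Let $\xi$ be an entry, $\xi'$ an independent copy, and $0\ne y\in\Z/a\Z$. Balance at a prime dividing the order of $y$ gives $\P(y(\xi-\xi')\ne0)\ge\alpha$. Hence $|\E e^{2\pi iy\xi/a}|^2\le1-\alpha(1-\cos(2\pi/a))$. So whenever $w\in(\Z/a\Z)^n$ has more than $cn$ nonzero coordinates,
\begin{equation}\label{eq:char}
|\E e^{2\pi i\,w\cdot X_j/a}|\le\exp\big(-cd(1-\cos(2\pi/a))/2\big)=o(1).
\end{equation}
The same holds with any $p\in S$ in place of $a$.

Fix $h\ge1$, and let $A$ consist of the first $n-h$ columns of $M$. We claim that for $p\in S$,
\begin{equation}\label{eq:indep}
\P(\text{the columns of $A$ are dependent mod }p)\le c^{-1}p^{-h}+o(1).
\end{equation}
By Proposition \ref{prop:sparse}(a), the space $V_p(A_{-j})^\perp$ contains no sparse vector with probability $1-o(1)$, uniformly in $j$. Condition on such an $A_{-j}$ and choose an $h$-dimensional subspace $U\subset V_p(A_{-j})^\perp$. Fourier inversion on $U$ and \eqref{eq:char} give $\P(X_j\perp U)=p^{-h}+o(1)$. Thus $\P(X_j\in V_p(A_{-j}))\le p^{-h}+o(1)$.

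By Proposition \ref{prop:sparse}(a) applied to $A^{\mathsf T}$, with probability $1-o(1)$ every dependence among the columns of $A$ involves more than $cn$ of them. Such a dependence gives $X_j\in V_p(A_{-j})$ for more than $cn$ indices $j$. Markov's inequality now gives \eqref{eq:indep}.

So, outside an event of probability $O_S(2^{-h})+o(1)$, for every $p\in S$ the columns of $A$ are independent mod $p$ and $V_p(A)^\perp$ has no sparse vector. Condition on such an $A$. Then $\cok A\simeq(\Z/a\Z)^h$.

A nontrivial character of $\cok A$ is given by some $w\ne0$ with $w^{\mathsf T}A=0$. Some multiple of $w$ has prime order $p$, and so equals $(a/p)w'$ with $0\ne w'\in V_p(A)^\perp$. Hence $w$ has more than $cn$ nonzero coordinates. By \eqref{eq:char}, the images in $\cok A$ of the remaining $h+u$ independent columns are within $o(1)$ of uniform in total variation.

Let $U_h$ be a uniform $h\times(h+u)$ matrix over $\Z/a\Z$. We have shown that
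\[
\limsup_{n\to\infty}\big|\P(\cok(M\bmod a)\simeq G)-\P(\cok U_h\simeq G)\big|=O_S(2^{-h}).
\]
As $h\to\infty$, $\P(\cok U_h\simeq G)$ tends to the right side of \eqref{eq:local}. This is the classical uniform case, and also the case of \cite[Corollary 3.4]{W} with entries uniform on $\{0,\dots,a-1\}$.
\end{proof}

\section{Swapping at all primes at once}\label{sec:swap}

From here until Theorem \ref{thm:large} is proved, $M$ is as in that theorem, with columns $X_1,\dots,X_m$. Put
\[
\Lambda=\alpha(1-\alpha)n,\qquad\eps_0=2\sqrt\alpha.
\]
Let $\Delta_{ij}$ be the difference of two independent copies of $M_{ij}$.

Fix a column index $j$ and a prime $p$. A \emph{step} is the random integer vector $\Delta e_i$, where $i$ is uniform in $\{1,\dots,n\}$ and, given $i$, the variable $\Delta$ has the law of $\Delta_{ij}$ conditioned on $p\nmid\Delta_{ij}$. Let $Y_k^{j,p}\in\Z^n$ be the sum of $k$ independent steps.

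Write $\chi(x)=\exp(2\pi\sqrt{-1}\,x/p)$. The characteristic function of a step modulo $p$ is
\[
\varphi_j(w)=\frac1n\sum_{i=1}^nf_{ij}(w_i),\qquad f_{ij}(y)=\E[\chi(y\Delta_{ij})\mid p\nmid\Delta_{ij}].
\]
Since $\Delta_{ij}$ is symmetric, $f_{ij}$ takes values in $[-1,1]$. Its average over $y\in\F_p$ is zero. By Lemma \ref{lem:two},
\[
|\E\chi(yM_{ij})|^2=1-\P(p\nmid\Delta_{ij})\,(1-f_{ij}(y))\le\exp\big(-2\alpha(1-\alpha)(1-f_{ij}(y))\big).
\]
Hence $|\E\chi(w\cdot X_j)|\le e^{-\Lambda+\Lambda\varphi_j(w)}$.

For a subspace $V\subset\F_p^n$, with $w$ uniform in $V^\perp$, define
\[
g(V)=\max_j\ 2e^{-\Lambda}\,\E_{w\in V^\perp}\cosh(\Lambda\varphi_j(w)).
\]
By Fourier inversion, for every $j$,
\begin{equation}\label{eq:g}
\P(X_j\in V)\le g(V),\qquad\P(Y_k^{j,p}\in V)=\E_{w\in V^\perp}\varphi_j(w)^k.
\end{equation}
Here and below, an integer vector lies in $V$ if its reduction does. Note also that $g(V)\ge2e^{-\Lambda}\ge e^{-d}$.

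\begin{definition}
A subspace $V\subset\F_p^n$ is \emph{swappable} if there are integers $1\le j\le m$, $1\le k\le n$ and $\eps_0n\le r\le n$ such that
\[
\P(Y_k^{j,p}\in V\setminus W)\ge\frac{10n}r\,g(V)\qquad\text{for every subspace $W\subset V$ with $\dim W<r$.}
\]
We call $(j,k,r)$ a \emph{type} of $V$. Taking $W=V$ shows that necessarily $r\le\dim V$.
\end{definition}

\begin{proposition}\label{prop:swap}
Let $A$ be formed by a fixed set of columns of $M$. With probability at least $1-e^{-d}$, the space $V_p(A)$ is not swappable for any prime $p$ that is at most $2e^d$ or is a torsion prime of $A$.
\end{proposition}

\begin{proof}
There are $e^{O(d)}$ types, and each has $r\ge2d/\sqrt{\alpha_0}$. As $\alpha_0$ is small, it suffices to bound the failure probability for one type $(j,k,r)$ by $e^{O(d)-r}$. We may assume $r\le m$. Since $\sum_{i\le r}\binom mi\le(em/r)^r\le(3n/r)^r$, we have
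\begin{equation}\label{eq:binom}
\Big(\frac r{10n}\Big)^r\sum_{i\le r}\binom mi\le e^{-r}.
\end{equation}
Let $\mathcal V_p$ be the set of subspaces of $\F_p^n$ of this type. Let $Y^p$ be an $n\times r$ integer matrix, independent of $M$, whose columns are independent copies of $Y_k^{j,p}$. For $V\in\mathcal V_p$, let $E_V$ be the event that these columns lie in $V$ and are linearly independent mod $p$. Exposing them one at a time gives
\begin{equation}\label{eq:EV}
\P(E_V)\ge(10n\,g(V)/r)^r.
\end{equation}

\emph{Step 1: one prime.} Suppose $V_p(A)=V$ and $E_V$ holds. By the exchange lemma there is a set $R$ of $r$ columns of $A$ such that the concatenated matrix $(Y^p,A_{-R})$ spans $V$ mod $p$. For fixed $R$, the columns in $R$ are independent of $(Y^p,A_{-R})$, and each lies in $V$ with probability at most $g(V)$. So
\[
\P(V_p(A)=V)\,\P(E_V)\le g(V)^r\sum_{|R|=r}\P\big(V_p(Y^p,A_{-R})=V\big).
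\]
Use \eqref{eq:EV}, sum over $V\in\mathcal V_p$, and apply \eqref{eq:binom}. For every prime $p$ we obtain
\begin{equation}\label{eq:onep}
\P(V_p(A)\in\mathcal V_p)\le e^{-r}.
\end{equation}

\emph{Step 2: keeping the torsion.} Suppose in addition that $p$ is a torsion prime of $A$, so that $\rank_\Q A>\dim V$. We can return one column of $R$ to $(Y^p,A_{-R})$ so that the resulting matrix has rational rank greater than $\dim V$. Indeed, if the rational rank of $(Y^p,A_{-R})$ already exceeds $\dim V$, any column will do. Otherwise some column in $R$ lies outside its rational span, and we return that one.

The span mod $p$ is still $V$. So there is a set $R'$ of $r-1$ columns such that $V_p(Y^p,A_{-R'})=V$ and $p$ is a torsion prime of $(Y^p,A_{-R'})$. We repeat the computation of Step 1 with $R'$ in place of $R$. It loses one factor $g(V)^{-1}\le e^d$, and gives
\begin{multline}\label{eq:tors}
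\P\big(V_p(A)\in\mathcal V_p,\ p\text{ is a torsion prime of }A\big)\\
\le e^d\Big(\frac r{10n}\Big)^r\sum_{|R'|=r-1}\P\big(p\text{ is a torsion prime of }(Y^p,A_{-R'})\big).
\end{multline}

\emph{Step 3: summing over primes.} Call $p$ \emph{exceptional} if $p\le2e^d$, or if
\[
\P(p\text{ divides }\Delta_{ij}\mid\Delta_{ij}\ne0)>n^{-2}\quad\text{for some }i.
\]
A nonzero $\Delta_{ij}$ has at most $\log_2(2B)$ prime factors. So by \eqref{eq:sizes} there are at most $2e^d+n^3\log_2(2B)=e^{O(d)}$ exceptional primes. By \eqref{eq:onep}, they contribute $e^{O(d)-r}$ in total.

Define $Y$ in the same way as $Y^p$, but conditioning on $\Delta_{ij}\ne0$ instead of $p\nmid\Delta_{ij}$. The law of $Y$ does not depend on $p$. The matrix $Y^p$ is built from $kr\le n^2$ steps. So if $p$ is not exceptional, the law of $Y^p$ is at most $(1-n^{-2})^{-n^2}\le4$ times the law of $Y$. The sum of \eqref{eq:tors} over all non-exceptional primes is therefore at most
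\[
4e^d\Big(\frac r{10n}\Big)^r\sum_{|R'|=r-1}\E\,\#\{\text{torsion primes of }(Y,A_{-R'})\}.
\]
The matrix $(Y,A_{-R'})$ has $n$ rows and entries bounded by $2nB$. By Lemma \ref{lem:primes} and \eqref{eq:sizes}, it has $e^{O(d)}$ torsion primes. By \eqref{eq:binom}, the last display is at most $e^{O(d)-r}$.
\end{proof}

\section{Subspaces that are not swappable}\label{sec:fourier}

\begin{lemma}\label{lem:odl}
Let $W\subset\F_p^n$ be a subspace with $\dim W\le\eps n$, and let $k\ge0$ be even. Then
\[
\P(Y_{k+2}^{j,p}\in W)\le4\eps^2\,\P(Y_k^{j,p}\in W)+2e^{-\eps^2n/2}.
\]
\end{lemma}

\begin{proof}
Let $w$ be uniform in $W^\perp$. There is a set $I$ of $\dim W^\perp\ge(1-\eps)n$ indices such that the $w_i$, $i\in I$, are independent and uniform in $\F_p$. The variables $f_{ij}(w_i)$, $i\in I$, are then independent with mean zero. The other indices contribute at most $\eps$ to $|\varphi_j(w)|$. Hoeffding's inequality gives $\P(|\varphi_j(w)|>2\eps)\le2e^{-\eps^2n/2}$. Now average the inequality $\varphi_j^{k+2}\le4\eps^2\varphi_j^k+\mathbf 1_{|\varphi_j|>2\eps}$ over $W^\perp$ and use \eqref{eq:g}.
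\end{proof}

\begin{proposition}\label{prop:flat}
For $n$ large, the following holds for every odd prime $p$. If $V\subset\F_p^n$ is not swappable and $V^\perp$ contains no sparse vector, then
\[
g(V)\le\frac4{|V^\perp|}+4\tau.
\]
\end{proposition}

\begin{proof}
Let $j$ attain the maximum defining $g=g(V)$. Write $\varphi=\varphi_j$, $Y_k=Y_k^{j,p}$, $N=|V^\perp|$ and $q_k=\P(Y_k\in V)$. Expanding the hyperbolic cosine gives
\begin{equation}\label{eq:pois}
g=2\sum_{\nu\text{ even}}\pi_\nu q_\nu,\qquad\text{where }\pi_\nu=e^{-\Lambda}\Lambda^\nu/\nu!.
\end{equation}
Set $K=500$, $\gamma=1/(60K^2)$ and $\eps_1=e^{-1/\gamma}/2$. We take $\alpha_0$ so small that $\eps_0\le\eps_1$.

\emph{Step 1: a recursion.} Let $\eps_0\le\eps\le1/4$, and let $k\ge0$ be even with $k+2\le n$. The triple $(j,k+2,\lceil\eps n\rceil)$ is not a type of $V$. So some subspace $W\subset V$ with $\dim W<\eps n$ satisfies $\P(Y_{k+2}\in V\setminus W)<10g/\eps$. Also $2e^{-\eps^2n/2}\le2e^{-2d}\le g$. Lemma \ref{lem:odl} therefore gives
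\[
q_{k+2}\le4\eps^2q_k+11g/\eps.
\]
Iterating, and using $4\eps^2\le1/4$, we get
\begin{equation}\label{eq:rec}
q_{k+l}\le(2\eps)^lq_k+15g/\eps\qquad(k,l\ge0\text{ even},\ k+l\le n,\ \eps_0\le\eps\le\tfrac14).
\end{equation}

\emph{Step 2: a short walk.} Let $l$ be the least even integer with $l\ge\gamma\Lambda$, and from now on put $k=2l$. Since $\Lambda\to\infty$, we have $l\to\infty$ and $2K^2k\le\Lambda/10$. Apply \eqref{eq:rec} first with $\eps=\eps_1$, starting from $q_0=1$, and then with $\eps=1/4$. For large $n$,
\begin{equation}\label{eq:qk}
q_l\le e^{-\Lambda}+15g/\eps_1\le16g/\eps_1,\qquad q_k\le2^{-l}q_l+60g\le61g.
\end{equation}

\emph{Step 3: long walks.} We show that
\begin{equation}\label{eq:long}
q_\nu\le1/N+g/8\qquad\text{for all even }\nu\ge\Lambda/10.
\end{equation}
Put $\psi(w)=\sqrt{1-\varphi(w)^2}$. Since $\psi(w)^2=\frac12\E|1-\chi(w\cdot Y_2)|^2$, the triangle inequality in $L^2$ gives $\psi(w+w')\le\psi(w)+\psi(w')$.

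Let $0\ne w\in V^\perp$. As $w$ is not sparse, the symmetric variable $w\cdot Y_1\in\F_p$ is nonzero with probability greater than $c$. As $p$ is odd, its atoms are at most $\max(1-c,1/2)=1-c$. Hence
\[
\frac1p\sum_{y\in\F_p}\varphi(yw)^2=\P(w\cdot Y_2=0)\le1-c.
\]
So the set $\Omega=\{w\in V^\perp:\psi(w)<\sqrt c\}$ contains no nontrivial subgroup.

List the nonzero elements of $V^\perp$ as $w_1,\dots,w_{N-1}$ so that $\psi_i=\psi(w_i)$ is nondecreasing. Suppose $K\psi_i<\sqrt c$, and let $T=\{0,w_1,\dots,w_i\}$. A sum of at most $K$ copies of $T$ lies in $\Omega$. It contains $0$, hence contains its own stabilizer, which must therefore be trivial. By Kneser's theorem, the sum of $K$ copies has at least $Ki+1$ elements. Thus $Ki\le N-1$ and $\psi_{Ki}\le K\psi_i$.

Since $e^{-2x}\le1-x$ on $[0,1/2]$, it follows that $(1-\psi_i^2)^{2K^2}\le1-K^2\psi_i^2\le1-\psi_{Ki}^2$. As $\nu\ge2K^2k$, we obtain
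\[
\varphi(w_i)^\nu\le\varphi(w_{Ki})^k\qquad\text{if }K\psi_i<\sqrt c.
\]
For the other indices we use $\nu-k\ge K^2k$, which gives
\[
\varphi(w_i)^\nu\le e^{-ck/2}\varphi(w_i)^k\qquad\text{if }K\psi_i\ge\sqrt c.
\]
The sequence $\varphi(w_i)^k$ is nonnegative and nonincreasing, so $\sum_i\varphi(w_{Ki})^k\le K^{-1}\sum_i\varphi(w_i)^k$. Summing over $i$ and adding the term $w=0$ gives
\[
q_\nu\le1/N+(1/K+e^{-ck/2})\,q_k.
\]
Since $61/500<1/8$, this and \eqref{eq:qk} prove \eqref{eq:long}.

\emph{Step 4: summation.} For even $\nu<\Lambda/10$, \eqref{eq:rec} gives $q_\nu\le(2\eps_0)^\nu+15g/\eps_0$. Insert this and \eqref{eq:long} into \eqref{eq:pois}:
\[
g\le\frac2N+\frac g4+2e^{-(1-2\eps_0)\Lambda}+\frac{30g}{\eps_0}\sum_{\nu<\Lambda/10}\pi_\nu.
\]
For $\alpha\le1/10$ we have
\[
\sum_{\nu<\Lambda/10}\pi_\nu\le10^{\Lambda/10}\sum_{\nu\ge0}10^{-\nu}\pi_\nu=10^{\Lambda/10}e^{-0.9\Lambda}\le e^{-0.6d}\le n^{-0.6}.
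\]
Also $1/\eps_0\le\sqrt n$. So the last term in the bound for $g$ is at most $g/4$ when $n$ is large. Finally, $(1-2\eps_0)\Lambda=(1-4\sqrt\alpha)(1-\alpha)d\ge(1-5\sqrt\alpha)d$. Hence $g/2\le2/N+2\tau$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Let $A$ be obtained from $M$ by deleting one or two specified columns. Call $A$ \emph{good} if
\begin{equation}\label{eq:good}
V_p(A)=\F_p^n\qquad\text{or}\qquad g(V_p(A))\le4/p+4\tau
\end{equation}
for every odd prime $p$ that is at most $2e^d$ or is a torsion prime of $A$. By Propositions \ref{prop:sparse}(b), \ref{prop:swap} and \ref{prop:flat}, $A$ is good with probability $1-O(\eta)$. Given $A$, the deleted columns are independent, and each lies in $V_p(A)$ with probability at most $g(V_p(A))$.

Let $\mathcal S$ be the event that $Mx=0$ for some prime $p$ and some sparse $x\in\F_p^m$. Proposition \ref{prop:sparse}(b), applied to $M^{\mathsf T}$, gives $\P(\mathcal S)=O(\eta)$. Write $M_{-ij}$ for $M$ with columns $i\ne j$ deleted. It has at most $n-1$ columns, so its span is always a proper subspace.

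\emph{Step 1: the rational rank.} We claim that for every $j$,
\begin{equation}\label{eq:Qrank}
\P(\rank_\Q M_{-j}<m-1)=O(\eta).
\end{equation}
Choose a prime $p\in(e^d,2e^d]$. If the columns of $M_{-j}$ are dependent over $\Q$, they are dependent mod $p$. Outside $\mathcal S$, we then have $X_i\in V_p(M_{-ij})$ for more than $cn$ indices $i$. By \eqref{eq:good}, each of these events has probability at most $O(\eta)+4/p+4\tau=O(\eta)$. Markov's inequality proves \eqref{eq:Qrank}.

\emph{Step 2: a fixed pair of columns.} For $i\ne j$, let $E_{ij}$ be the event that $X_i,X_j\in V_p(M_{-ij})$ for some prime $p>z$. We claim that $\P(E_{ij})=O(1/z+\eta)$.

For the primes $p\le1/\tau\le e^d$, condition on $M_{-ij}$. By \eqref{eq:good}, these primes together contribute at most
\[
\P(M_{-ij}\text{ is not good})+\sum_{p>z}(8/p)^2=O(\eta+1/z).
\]

For the primes $p>1/\tau$, condition on $M_{-j}$. At a cost of $O(\eta)$, we may assume that it is good and has rational rank $m-1$. If $X_i\in V_p(M_{-ij})$, then $V_p(M_{-j})=V_p(M_{-ij})$ has dimension at most $m-2$. So this space is proper, and $p$ is a torsion prime of $M_{-j}$. By Lemma \ref{lem:primes} there are $O(nL)$ such primes, all determined by $M_{-j}$. For each of them, \eqref{eq:good} shows that $X_j\in V_p(M_{-j})$ with conditional probability at most $8\tau$. These primes therefore contribute $O(\eta+nL\tau)=O(\eta)$, by \eqref{eq:sizes}. This proves the claim.

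\emph{Step 3: averaging over pairs.} Suppose that $\mathcal S$ fails and that $\rank_{\F_p}M\le m-2$ for some $p>z$. The kernel of $M$ in $\F_p^m$ has dimension at least $2$. Choose a nonzero kernel vector $x$. For each $j$ with $x_j\ne0$, choose a nonzero kernel vector $y$ with $y_j=0$. For each $i$ with $y_i\ne0$ we have
\[
X_i\in V_p(M_{-ij}),\qquad X_j\in V_p(M_{-j})=V_p(M_{-ij}).
\]
Neither $x$ nor $y$ is sparse, so $E_{ij}$ holds for at least $c^2n^2$ ordered pairs. By Markov's inequality, the probability in the theorem is at most
\[
\P(\mathcal S)+(cn)^{-2}\sum_{i\ne j}\P(E_{ij})=O(1/z+\eta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first check that \eqref{H} holds after decreasing $\alpha$.

In cases (a) and (b), replace $d$ by $\min(d,2\log n)$, so that $\tau\sim e^{-d}$. In case (a), $\eta=O_B(ne^{-d})\to0$. In case (b),
\[
\eta\le ndL\tau=O_T\Big(\frac{n\log^2n}{\log\log n}\,e^{-d}\Big)\to0.
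\]
For the other cases put $H=\log n+\log\log B$, so that $\eta\le de^H\tau$. In case (c), take $d=(1+\delta)H$. Then $\alpha\to0$ and $\eta\le e^{-(\delta-o(1))H}\to0$. In case (d), take $C_0=3/\alpha_0$ and $d=3H$. The hypothesis forces $H\le n/C_0$, so the new $\alpha$ is at most $\alpha_0$. We may assume $5\sqrt{\alpha_0}\le1/3$, and then $\eta\le3He^{-H}\to0$.

Now assume \eqref{H}. Fix $z\ge2$, and let $S$ be the set of primes up to $z$.

Let $u\ge1$. Apply Theorem \ref{thm:large} to the first $n+1$ columns. With probability $1-O(1/z)-o(1)$, the matrix $M$ is surjective modulo every prime $p>z$. On this event $\cok M$ is finite and isomorphic to $\cok M\otimes\Z_S$. For $z\ge|G|$, Theorem \ref{thm:local} gives
\[
\P(\cok M\simeq G)=\frac1{|G|^u|\Aut G|}\prod_{p\le z}\prod_{k\ge u+1}(1-p^{-k})+O(1/z)+o(1).
\]
Letting $n\to\infty$ and then $z\to\infty$ proves \eqref{eq:global}.

Let $u\ge0$. The group $\cok M$ is cyclic exactly when $\rank_{\F_p}M\ge n-1$ for all $p$. By Theorem \ref{thm:large} applied to the first $n$ columns, this holds for all $p>z$ with probability $1-O(1/z)-o(1)$. The limit in \eqref{eq:local} is a probability measure, so we may sum \eqref{eq:local} over cyclic $G$. The probability that the rank condition holds for all $p\le z$ therefore tends to
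\[
\prod_{p\le z}\Big(1+\sum_{l\ge1}\frac1{p^{lu}\,p^{l-1}(p-1)}\Big)\prod_{k\ge u+1}(1-p^{-k})
=\prod_{p\le z}\Big(1+\frac1{p^{u+1}(p-1)}\Big)\prod_{k\ge u+2}(1-p^{-k}).
\]
Letting $z\to\infty$ proves \eqref{eq:cyclic}.
\end{proof}

\section{Sharpness}

The zero-row obstruction in case (a) is well known. That some bound on the entries is necessary was observed by Koplewitz \cite[Section 4.4]{Ko}.

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
In each case we find $y\to\infty$ such that, with probability at least a constant times $1/n$, a given row is divisible by some prime greater than $y$. The rows are independent, so $|\cok M|>y$ with probability bounded away from zero. This is incompatible with \eqref{eq:global}, whose right side is a probability measure on finite groups.

(a) Take Bernoulli entries of mean $\alpha$. A row is zero with probability $(1-\alpha)^{n+u}$, which is at least a constant times $1/n$.

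(b) Increasing $\alpha$, we may assume $d=\log n+2\log\log n-\log\log\log n+O(1)$. Put
\[
k=\lceil\log n\rceil,\qquad l=\Big\lfloor\frac{T\log n}{3\log\log n}\Big\rfloor,\qquad\alpha'=\frac\alpha{1-1/k}.
\]
Choose $l$ disjoint sets of $k$ primes in $(\log n,\log^3n]$. With probability $1-\alpha'$ let $\xi=0$. Otherwise let $\xi$ be a product of $l$ primes, one chosen uniformly and independently from each set.

Then $|\xi|\le n^T$. Modulo any prime, the zero class has probability at most $1-\alpha'+\alpha'/k=1-\alpha$, and every other class has probability at most $\alpha'$. So $\xi$ is $\alpha$-balanced.

Since $\alpha'n=d+O(1)$, a row has exactly two nonzero entries with probability $\asymp d^2e^{-d}\asymp(\log\log n)/n$. These two entries share a prime factor with probability $1-(1-1/k)^l\asymp_T1/\log\log n$. The product is of order $1/n$.

(c), (d) In both cases $\alpha\le1/2$ and $nL(1-\alpha)^n\to\infty$. Put $y=(\log B)/10$, and let $Q$ be the product of the primes in $(y,2y]$. There are $\asymp L$ such primes, and $2Q\le2\cdot4^{2y}\le B$.

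By the Chinese remainder theorem, choose a random $\xi_0\in[0,Q)$ whose residues modulo these primes are independent Bernoulli variables of mean $\alpha$. Let $\xi=\xi_0+Q\beta$, where $\beta$ is independent of $\xi_0$ and uniform on $\{0,1\}$. Then $|\xi|\le B$. The variable $\xi$ is $\alpha$-balanced at the primes dividing $Q$, and $\frac12$-balanced at all other primes.

A row vanishes modulo each $p\mid Q$ with probability $(1-\alpha)^{n+u}$, independently for different $p$. So it vanishes modulo at least one of them with probability $\asymp_u\min(1,L(1-\alpha)^n)$. This exceeds $1/n$ for large $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CL} H. Cohen and H. W. Lenstra, Jr., \emph{Heuristics on class groups of number fields}, Lecture Notes in Math. 1068, Springer, 1984, 33--62.

\bibitem{Ha} G. Hal\'asz, \emph{Estimates for the concentration function of combinatorial number theory and probability}, Period. Math. Hungar. 8 (1977), 197--211.

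\bibitem{JLY} J. Jung, J. Lee and M. Yu, \emph{Sharp threshold for universality of cokernels of classical random matrix models over the $p$-adic integers}, arXiv:2603.12879.

\bibitem{KKS} J. Kahn, J. Koml\'os and E. Szemer\'edi, \emph{On the probability that a random $\pm1$-matrix is singular}, J. Amer. Math. Soc. 8 (1995), 223--240.

\bibitem{Ko} S. Koplewitz, \emph{Random graphs, sandpile groups, and surjectivity of random matrices}, Ph.D. thesis, Yale University.

\bibitem{L} J. Lee, \emph{Sharp threshold for universality of cokernels of random matrices over finite fields}, Proc. London Math. Soc. 133 (2026); arXiv:2511.13070.

\bibitem{Ma} K. Maples, \emph{Singularity of random matrices over finite fields}, arXiv:1012.2372.

\bibitem{NP} H. H. Nguyen and E. Paquette, \emph{Surjectivity of near-square random matrices}, Combin. Probab. Comput. 29 (2020); arXiv:1802.00001.

\bibitem{NW} H. H. Nguyen and M. M. Wood, \emph{Random integral matrices: universality of surjectivity and the cokernel}, Invent. Math. 228 (2022), 1--76.

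\bibitem{O} A. M. Odlyzko, \emph{On subspaces spanned by random selections of $\pm1$ vectors}, J. Combin. Theory Ser. A 47 (1988), 124--133.

\bibitem{RV} M. Rudelson and R. Vershynin, \emph{The Littlewood--Offord problem and invertibility of random matrices}, Adv. Math. 218 (2008), 600--633.

\bibitem{S} J. Shen, \emph{Sharp threshold for universality of rational canonical forms over a finite field}, arXiv:2609.01413.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\bibitem{W} M. M. Wood, \emph{Random integral matrices and the Cohen--Lenstra heuristics}, Amer. J. Math. 141 (2019), 383--398; arXiv:1504.04391.

\bibitem{Dav} \emph{Davenport constants of high-dimensional integer sets}, preprint, arXiv:2611.14140.

\bibitem{Inh} \emph{Universality of the cokernels of random $p$-adic matrices with inhomogeneously balanced columns}, preprint, arXiv:2606.02180.

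\bibitem{Par} \emph{Universality for cokernels of partially random integral matrices}, preprint, arXiv:2607.06952.

\bibitem{Roots} \emph{Universality thresholds for $p$-adic roots}, preprint, arXiv:2612.14187.

\end{thebibliography}

\end{document}
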